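\documentclass[11pt]{article}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\U}{\mathcal U}
\newcommand{\bV}{\mathbf V}
\newcommand{\Leb}{\mathrm{Leb}}

\begin{document}
\title{The maximum of the critical two dimensional\\ stochastic heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the largest mass given by the critical two dimensional stochastic heat flow to a disc of radius $r$ in a bounded region is almost surely $r^2\exp((4+o(1))\sqrt{\log(1/r)})$. We also compute the multifractal spectrum on this scale. The proof carries over to the flow a barrier argument for branching Brownian motion with decreasing variance. Along the way we prove that the $q$-th moment of the flow is at most $\exp(e^{Cq})$.
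\end{abstract}

\section{Introduction and statement of results}

The stochastic heat equation in $\R^2$ is defined through a regularization. Let $\xi$ be a space-time white noise. Fix a smooth, radial, nonincreasing probability density $\varphi$ supported in the disc of radius $1/2$. Put $\varphi_\eps=\eps^{-2}\varphi(\cdot/\eps)$, and let $\xi_\eps$ be the convolution in space of $\xi$ with $\varphi_\eps$. For a fixed $\vartheta\in\R$, consider the It\^o equation
\begin{equation}\label{she}
\partial_t u=\tfrac12\Delta u+\beta u\,\xi_\eps,\quad u(0,\cdot)=1,\qquad
\beta^2=\frac{2\pi}{|\log\eps|}+\frac{\vartheta}{|\log\eps|^2}.
\end{equation}
The solution $u(t,x)$ is the partition function of a Brownian polymer ending at $x$.

The constant $2\pi$ in \eqref{she} is critical \cite{BC98,CSZ17}. As $\eps\to0$, the measure $u(t,x)dx$ converges in law, in the vague topology, to a random measure $Z_t$. This is the \emph{critical stochastic heat flow} started from Lebesgue measure. It was constructed from lattice polymers by Caravenna, Sun and Zygouras \cite{CSZ23}, and the convergence for \eqref{she} is due to Tsai \cite{Ts24}. Each nonempty open set has positive $Z_t$-measure almost surely \cite{CT25,Na25}. Convergence and positivity are the only facts about $Z_t$ that our proofs use.

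Our subject is the height of the peaks of $Z_t$. Fix $t>0$ and a bounded nonempty open set $D\subset\R^2$. With $B(x,r)$ the open disc, set
$$M_r=\sup_{x\in D}\frac{Z_t(B(x,r))}{r^2},\qquad K=\log\frac1r .$$
The measure $Z_t$ is singular, but it belongs to every H\"older space of negative order \cite{CSZ25}, so $\log M_r=o(K)$. For fixed $x$, the logarithm of $Z_t(B(x,r))/r^2$ is asymptotically Gaussian with variance $\log K$ \cite{GT26}. For fixed $q$, the $q$-th moment of this ratio is $K^{q(q-1)/2+o(1)}$ \cite{LZ24}. To our knowledge, the order of $\log M_r$ has not been determined.

The answer is known below the critical point. For the lattice polymer of length $N$ with Gaussian weights and relative disorder strength $\hat\beta<1$, Cosco, Nakajima and Zeitouni \cite{CNZ25} proved that the maximum of the log partition function over a box of side $\sqrt N$ is asymptotic to a constant times $\sqrt{\log N}$. Their constant is that of a branching random walk with decreasing variance. This is the work closest to ours. It relies on bounds for moments of order $\sqrt{\log N}$ in weak disorder; see \cite{CZ23,CN25} for such bounds.

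The same picture predicts the answer for $Z_t$. The spatial scale $e^{-k}$ should contribute to the logarithm of the mass an increment of variance $\sigma^2(k)=1/k$, while the number of discs grows like $e^{2k}$. When the variance decreases, the maximum of a branching Brownian motion follows the highest curve that is reachable at all intermediate times, see Fang and Zeitouni \cite{FZ12} and the earlier \cite{BK04}. Here that curve is $2\int_0^K\sigma(k)dk=4\sqrt K$. It lies far below the value $2\sqrt{K\log K}$ suggested by independent discs. We prove this prediction.

\begin{theorem}\label{t-max}
There is a constant $C$ such that almost surely, for all small $r$,
$$4\sqrt K-CK^{3/8}\le \log M_r\le 4\sqrt K+CK^{1/6}\log K .$$
\end{theorem}

The lower levels can be described too. The function $\gamma(\alpha)=2\sqrt\alpha\,(2-\log\alpha)$ is an increasing bijection from $(0,1)$ to $(0,4)$.

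\begin{theorem}\label{t-spec}
For each $\alpha\in(0,1)$, almost surely as $r\to0$,
$$\Leb\big\{x\in D:\ Z_t(B(x,r))\ge r^2e^{\gamma(\alpha)\sqrt K}\big\}=r^{2\alpha(1-\log\alpha)+o(1)} .$$
\end{theorem}

Both results rest on a moment estimate, which also gives the following.

\begin{theorem}\label{t-mom}
There is a constant $C$ such that for all integers $q\ge2$ and all $r\le1/3$,
$$\E\, Z_t(B(0,r))^q\le \exp(e^{Cq})\,r^{2q}K^{q(q-1)/2}.$$
\end{theorem}

Growth of the form $\exp(e^{\Theta(q)})$ was predicted in \cite{Ra99}. Ganguly and Nam \cite{GN25} proved the lower bound, and the best upper bound we know of was $\exp(e^{Cq^2})$, see \cite{GQT21,GN25}. Theorem \ref{t-mom} closes this gap, and removes the $o(1)$ from the upper bound of \cite{LZ24}.

The plan of the proof of Theorem \ref{t-max} is taken from \cite{FZ12}. For the upper bound we use an exponential tilt that increases with the scale. Each increase produces an error term, and below the barrier this term has a favorable sign. For the lower bound, a crude second moment estimate gives a small probability of success, and independent trials make it large. The flow has no underlying tree and no Girsanov formula, so we tilt by raising the mass to a power of order $\sqrt k$. The new ingredient is a heat kernel bound for that many particles at the critical coupling.

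\section{Proofs}

We first collect estimates on the moments of $u$. We fix a small $\eps$ and remove it only at the end. Constants $c,C>0$ may depend on $\varphi,\vartheta,t,D$, but never on $\eps$, $q$ or $K$. We write $u(s,A)=\int_Au(s,x)dx$.

Let $V=\beta^2\varphi_\eps*\varphi_\eps$. This function is radial, nonincreasing, supported in $B(0,\eps)$ and at most $C\beta^2\eps^{-2}$. Give a Brownian path $X$ on $[s,s']$ the weight
$$\exp\Big(\beta\int_s^{s'}\xi_\eps(\tau,X_\tau)d\tau-\tfrac12V(0)(s'-s)\Big).$$
The weight has mean one, and it depends only on the noise in $[s,s']$ within distance $\eps/2$ of the path. Let $\U_{s,s'}\mu$ be the weighted law of $X_{s'}$ when $X_s$ has initial measure $\mu$. The Feynman--Kac formula reads $u(s',\cdot)=\U_{s,s'}u(s,\cdot)$. Averaging over the noise,
\begin{equation}\label{replica}
\E\,(\U_{s,s'}\mu)(A)^q=\int Q_{s'-s}{\bf 1}_{A^q}\,d\mu^{\otimes q},
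\end{equation}
where $Q$ is the symmetric semigroup on $(\R^2)^q$ generated by $\frac12\Delta+\bV$, and $\bV(x)=\sum_{i<j}V(x_i-x_j)$.

Let $f$ be the smooth radial solution of $\Delta f+Vf=0$ on $\R^2$, normalized by $\int Vf=2\pi$. Its radial derivative at $y$ is $-(2\pi|y|)^{-1}\int_{B(0,|y|)}Vf$. On $B(0,\eps)$ this gives $f=f(0)(1+O(\beta^2))$, and hence $f=2\pi/\beta^2+O(1)=|\log\eps|+O(1)$. Therefore $f$ is nonincreasing in $|y|$, $|y||\nabla f|\le1$, $|\nabla f|\le C/\eps$, and
$$f(y)=\kappa(|y|)\ \text{ for }|y|\ge\eps,\qquad \kappa(\rho):=\log(a/\rho),$$
where $a=a(\eps)$ satisfies $|\log a|\le C$. We use the formula for $\kappa(\rho)$ for all $\rho>0$.

Products of two-body solutions are the standard trial functions for the Bose gas, see \cite{LSSY05}. We add a three-body factor that makes such a product a supersolution.

\begin{lemma}\label{l-super}
There is $c_0\in(0,1/6)$ with the following property. Let $\rho\ge\eps$, $\kappa=\kappa(\rho)$ and $2\le q\le c_0\kappa$. Then there is a smooth $\Psi\ge1$, bounded together with its derivatives, such that
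\begin{equation}\label{super}
(\tfrac12\Delta+\bV)\Psi\le\Lambda\rho^{-2}\Psi,\qquad \Lambda=Cq^2/\kappa,
\end{equation}
and, for every $\rho'\le\rho$,
\begin{equation}\label{psibound}
\Psi(x)\le e^{Cq^3/\kappa}\Big(\frac{\kappa(\rho')}{\kappa}\Big)^{\binom q2}\prod_{i<j}\Big(1\vee\frac{\rho'}{|x_i-x_j|}\Big)^{1/\kappa}.
\end{equation}
\end{lemma}

\noindent\textit{Proof of Lemma \ref{l-super}:}
Rescale diffusively so that $\rho=1$. Then $V$ is supported in the disc of radius $\delta=\eps/\rho\le1$, and $f(y)=\kappa+\log(1/|y|)$ outside this disc. Set $\langle y\rangle=(|y|^2+\delta^2)^{1/2}$ and
$$F(y)=f(y)+\tfrac12\log(1+|y|^2),\quad L(s)=\kappa+\log(1+1/s),\quad w(s)=\frac1{s(1+s)L(s)}.$$
Both $L$ and $w$ decrease. Treating $|y|\le\delta$ and $|y|>\delta$ separately, we get
\begin{equation}\label{Fprop}
F\ge\kappa,\qquad |F(y)-L(\langle y\rangle)|\le C,\qquad |\nabla\log F(y)|\le C_1w(\langle y\rangle).
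\end{equation}
Moreover $\Delta F+VF=2(1+|y|^2)^{-2}+\frac12V\log(1+|y|^2)\le C$.

Write $d_{ij}=\langle x_i-x_j\rangle$ and $w_{ij}=w(d_{ij})$. Below, $\sum_{i;\,j<l}$ runs over triples of distinct indices with $j<l$. With $h=1/\kappa-1/L\in[0,1/\kappa]$ and $A=16C_1^2$, define $\Psi=\exp(G_2+G_3)$, where
$$G_2=\sum_{i<j}\log\frac{F(x_i-x_j)}\kappa,\qquad G_3=A\sum_{i;\,j<l}h(d_{ij}+d_{il}).$$
Then $\Psi\ge1$ and $G_3\le Aq^3/\kappa$. Also
$$F(y)\le\kappa(\rho')+C+\log_+(\rho'/|y|)\le\kappa(\rho')e^{C/\kappa}(1\vee\rho'/|y|)^{1/\kappa},$$
which proves \eqref{psibound}.

To prove \eqref{super}, let $\Sigma=\sum_{i;\,j<l}w_{ij}w_{il}$. Expanding the square,
\begin{equation}\label{two}
\tfrac12\Delta G_2+\tfrac12|\nabla G_2|^2+\bV\le\sum_{i<j}\frac{\Delta F+VF}{F}(x_i-x_j)+C_1^2\Sigma\le\frac{Cq^2}\kappa+C_1^2\Sigma .
\end{equation}
Consider one term of $G_3$, and put $d=d_{ij}$, $d'=d_{il}$, $n=d+d'$. In the plane, $\Delta\langle y\rangle\ge1/\langle y\rangle$ and $|\nabla\langle y\rangle|\le1$. As a function of $x$, therefore, $n$ satisfies $\frac12\Delta n\ge n/(dd')$ and $\frac12|\nabla n|^2\le3$. We have $h'=-w/L$ and $h''(n)\le|h'(n)|(\frac1n+\frac1{1+n})$. Since $n/(dd')\ge4/n$,
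$$\tfrac12\Delta h(n)\le|h'(n)|\Big(-\frac n{4dd'}+\frac3{1+n}\Big)\le-\frac1{8dd'(1+n)L(n)^2}+\frac{18}{\kappa^2}.$$
For the last inequality, use $3\le n/(8dd')$ when $n\le1/6$, and $|h'(n)|\le6/\kappa^2$ otherwise. Now $(1+d)(1+d')\ge1+n$ and $L(d),L(d')\ge L(n)$. Hence
\begin{equation}\label{three}
\tfrac12\Delta G_3\le-\frac A8\Sigma+\frac{Cq^3}{\kappa^2}=-2C_1^2\Sigma+\frac{Cq^3}{\kappa^2}.
\end{equation}
It remains to bound the gradient terms. The number $n$ is at least each of $d_{ij},d_{il},d_{jl}$, and $|h'|\le w/\kappa$. Thus
$$|\nabla_mG_3|\le\frac{4A}\kappa\sum_{j<l;\ j,l\ne m}w_{mj}\wedge w_{ml},\qquad |\nabla_mG_2|\le C_1\sum_{p\ne m}w_{mp}.$$
For every $p$, the first sum is at most $q\sum_{j\ne m,p}w_{mj}$. By Cauchy--Schwarz, its square is at most $q^2\sum_{j<l}w_{mj}w_{ml}$. Consequently
$$\nabla G_2\cdot\nabla G_3+\tfrac12|\nabla G_3|^2\le C\Big(\frac q\kappa+\frac{q^2}{\kappa^2}\Big)\Sigma\le C_1^2\Sigma$$
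when $c_0$ is small. Adding this to \eqref{two} and \eqref{three} gives \eqref{super}.\qed

\medskip
The flow is a singular measure, so we need a bound on $Q$ that accepts singular data. We use Nash's method \cite{N58}, with a Sobolev inequality applied to one particle at a time.

\begin{lemma}\label{l-kernel}
In the setting of Lemma \ref{l-super}, the kernel of $Q$ satisfies
$$Q_{\rho^2}(x,y)\le\rho^{-2q}e^{Cq+Cq^3/\kappa}\,\Psi(x)\Psi(y).$$
\end{lemma}

\noindent\textit{Proof of Lemma \ref{l-kernel}:}
Again let $\rho=1$. For a positive Schwartz function $v$, set $\mathcal E(v)=\int|\nabla(v/\Psi)|^2\Psi^2$. We claim that if $\int v^2=1$, then
\begin{equation}\label{ent}
\int v^2\log v^2\le Cq+Cq^3/\kappa+3q\log\big(1+\mathcal E(v)/q\big).
\end{equation}
Fix $i$ and all coordinates other than $x_i$. Let $\omega(x_i)$ be the product of the factors of $\Psi$ that involve $i$. Then
$$1\le\omega\le e^{Cq^2/\kappa}\prod_{j\ne i}\big(1\vee|x_i-x_j|^{-1}\big)^{1/\kappa}.$$
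Since $6q\le\kappa$, the inequality of arithmetic and geometric means gives $\int_\square\omega^6\le Ce^{Cq^2/\kappa}$ for every unit square $\square$. Write the conditional density of $x_i$ under $v^2dx$ as $p=g^2\omega^2$. By Cauchy--Schwarz and the embedding $H^1(\square)\subset L^6(\square)$,
$$\int p^{3/2}\le Ce^{Cq^2/\kappa}\sum_\square\|g\|_{H^1(\square)}^3\le Ce^{Cq^2/\kappa}\Big(1+\int|\nabla g|^2\omega^2\Big)^{3/2}.$$
Jensen's inequality gives $\int p\log p\le2\log\int p^{3/2}$. Conditioning reduces entropy, so $\int v^2\log v^2$ is at most the sum over $i$ of the averages of $\int p\log p$. The corresponding sum of the averages of $\int|\nabla g|^2\omega^2$ is $\mathcal E(v)$. Concavity of the logarithm yields \eqref{ent}.

Jensen's inequality also bounds the left side of \eqref{ent} from below by $-2\log\int v$. By homogeneity, if $\int v\le1$ and $m=\int v^2$, then
\begin{equation}\label{nash}
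m^{1/(3q)}\le H\Big(1+\frac{\mathcal E(v)}{qm}\Big),\qquad H=e^{C+Cq^2/\kappa}.
\end{equation}
Take a smooth compactly supported $v_0\ge0$ with $\int v_0\Psi=1$, and let $v_s=e^{-\Lambda s}Q_sv_0$. By \eqref{super} and symmetry, $\int v_s\le\int v_s\Psi\le1$. Integration by parts gives, for $m(s)=\int v_s^2$,
$$m'=-\mathcal E(v_s)+2\int\frac{v_s^2}\Psi\big(\tfrac12\Delta+\bV-\Lambda\big)\Psi\le-\mathcal E(v_s).$$
By \eqref{nash}, the function $z=m^{1/(3q)}$ satisfies $z'\le-\frac z3(\frac zH-1)$. It follows that $z(1/2)\le7H$. Therefore $\|Q_{1/2}v_0\|_2\le e^{\Lambda/2}(7H)^{3q/2}\int v_0\Psi$. The lemma follows from $Q_1=Q_{1/2}Q_{1/2}$, symmetry and Cauchy--Schwarz.\qed

\medskip
Call a measure $\nu$ \emph{$(M,\rho)$-regular} if $\nu(\R^2)\le M\rho^2$ and $\nu(B(y,\lambda\rho))\le M\rho^2\sqrt\lambda$ for all $y$ and all $\lambda\le1$.

\begin{lemma}\label{l-mom}
In the setting of Lemma \ref{l-super}, let $\rho'\le\rho$, let $A$ have diameter at most $2\rho'$, and let $\nu$ be $(M,\rho)$-regular. With
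$\Gamma=(\rho')^{2q}e^{Cq+Cq^3/\kappa}(\kappa(\rho')/\kappa)^{\binom q2}$,
\begin{align}
\E\,(\U_{s,s+\tau}\Leb)(A)^q&\le\Gamma e^{\Lambda\tau/\rho^2}\quad\text{for all }\tau\ge0,\label{flat}\\
\E\,(\U_{s,s+\rho^2}\nu)(A)^q&\le\Gamma M^q.\label{rough}
\end{align}
\end{lemma}

\noindent\textit{Proof of Lemma \ref{l-mom}:}
Regularity gives $\int(1\vee\rho/|x-y|)^{1/6}\nu(dx)\le CM\rho^2$ for every $y$. Integrate one variable at a time, using the inequality of arithmetic and geometric means and $q/\kappa\le1/6$. This yields
$$\int\prod_{i<j}\big(1\vee\rho/|x_i-x_j|\big)^{1/\kappa}d\nu^{\otimes q}\le(CM\rho^2)^q.$$
By \eqref{psibound} with $\rho'=\rho$, we get $\int\Psi\,d\nu^{\otimes q}\le e^{Cq^3/\kappa}(CM\rho^2)^q$. Lebesgue measure on $A$ is $(C,\rho')$-regular, so in the same way $\int_{A^q}\Psi\le\Gamma$. Now \eqref{flat} follows from \eqref{replica}, symmetry and $Q_\tau1\le e^{\Lambda\tau/\rho^2}\Psi$. The bound \eqref{rough} follows from \eqref{replica} and Lemma \ref{l-kernel}.\qed

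\medskip
\noindent\textit{Proof of Theorem \ref{t-mom}:}
Choose $\rho$ with $\kappa(\rho)=q/c_0$. Then $\rho^{-2}\le e^{Cq}$, and $\rho\ge\eps$ once $\eps$ is small. For $r\le\rho$ and $s\le t$, \eqref{flat} gives
\begin{equation}\label{umom}
\E\,u(s,B(x,r))^q\le\exp(e^{Cq})\,r^{2q}\big(\log\tfrac1r\big)^{\binom q2}.
\end{equation}
For $r>\rho$, cover $B(x,r)$ by $C(r/\rho)^2$ discs of radius $\rho$ and use Minkowski's inequality. Let $\eps\to0$ and apply Fatou's lemma.\qed

\medskip
\noindent\textit{Proof of Theorem \ref{t-max}:}
Let $K$ be large, $r=e^{-K}$ and $\eps\le r$. The barrier will be imposed on a norm that also controls regularity. For a square $\square$ of the grid of mesh $\rho$, set
$$N_\rho(\mu,\square)=\rho^{-2}\sup_{n\ge0}\max_{\square'}2^{n/2}\mu(\square'),\qquad S_\rho(\mu,q)=\sum_\square N_\rho(\mu,\square)^q .$$
The maximum runs over the $4^n$ dyadic subsquares $\square'$ of $\square$ of side $2^{-n}\rho$. The restriction of $\mu$ to $\square$ is $(CN_\rho(\mu,\square),\rho)$-regular. Let $D^{+b}$ denote the $b$-neighborhood of $D$. By \eqref{umom} with $q=2$, for $s\le t$ and small $\rho$,
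\begin{equation}\label{start}
\E\sum_{\square\cap D^{+2}\ne\emptyset}N_\rho(u(s,\cdot),\square)^2\le C\rho^{-2}\sum_{n\ge0}2^{-n}\big(n+\log\tfrac1\rho\big)\le C\rho^{-2}\log\tfrac1\rho .
\end{equation}

We treat the upper bound first. The next lemma moves from one scale to a finer one.

\begin{lemma}\label{l-step}
In the setting of Lemma \ref{l-super}, let $\rho'\le\rho$. Let $\mu'$ be obtained by applying $\U_{s,s+\rho^2}$ to a deterministic measure $\mu$, keeping only the paths that stay within $K\rho$ of their starting point. Then
$$\E\,S_{\rho'}(\mu',q)\le\Big(\frac\rho{\rho'}\Big)^2\Big(\frac{\kappa(\rho')}\kappa\Big)^{q^2/2}K^{Cq}e^{Cq^3/\kappa}\,S_\rho(\mu,q).$$
\end{lemma}

\noindent\textit{Proof of Lemma \ref{l-step}:}
Fix a square $\square$ of the $\rho'$-grid. Only $CK^2$ squares of the $\rho$-grid can send mass to it. Let $N^*$ be the largest value of $N_\rho(\mu,\cdot)$ among them. The restriction of $\mu$ to their union is $(CK^2N^*,\rho)$-regular. Apply \eqref{rough} to each dyadic subsquare of $\square$, and note that
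$$\big(\kappa(2^{-n}\rho')/\kappa(\rho')\big)^{q^2/2}\le2^{nq^2/(2\kappa)}\le2^{nq/8}.$$
This gives
$$\E\,N_{\rho'}(\mu',\square)^q\le(CK^2N^*)^qe^{Cq^3/\kappa}\Big(\frac{\kappa(\rho')}\kappa\Big)^{q^2/2}\sum_{n\ge0}4^n2^{nq/2}4^{-nq}2^{nq/8}.$$
The series is bounded uniformly in $q\ge2$. Each square of the $\rho$-grid is used by at most $CK^2(\rho/\rho')^2$ squares $\square$, so summing over $\square$ finishes the proof.\qed

\medskip
The following is our counterpart of the barrier estimate \cite[Lemma 2.3]{FZ12}.

\begin{lemma}\label{l-barrier}
With probability at least $1-e^{-K^{1/7}}$,
$$\sup_{x\in D}u(t,B(x,r))\le r^2\exp\big(4\sqrt K+CK^{1/6}\log K\big).$$
\end{lemma}

\noindent\textit{Proof of Lemma \ref{l-barrier}:}
Let $j_0=\lceil K^{1/36}\rceil$ and $J=\lceil K^{1/6}\rceil$. Put $k_j=j^6$ for $j_0\le j<J$, and $k_J=K$. Let $r_j=e^{-k_j}$, $T_J=t$ and $T_j=T_{j+1}-r_j^2$. Let $\mu_{j_0}$ be the restriction of $u(T_{j_0},\cdot)$ to $D^{+2}$. Obtain $\mu_{j+1}$ from $\mu_j$ as in Lemma \ref{l-step}, on the interval $[T_j,T_{j+1}]$ with $\rho=r_j$.

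Since $K\sum_jr_j<1$, any path that ends in $D^{+1}$ and is missing from $\mu_J$ has broken one of the confinement conditions. Weights have mean one, so the expected weight of these paths is at most $CJe^{-K^2/4}$. Outside an event of probability $e^{-K}$, we thus have
\begin{equation}\label{lost}
u(t,D^{+1})-\mu_J(D^{+1})\le r^2 .
\end{equation}

Take the increasing exponents $p_{j_0}=2$ and $p_{j+1}=2\sqrt{k_j}=2j^3$. Define the barrier by $b_{j_0}=2k_{j_0}$ and
\begin{equation}\label{bdef}
b_{j+1}=b_j+\frac{2(k_{j+1}-k_j)}{p_{j+1}}+\frac{p_{j+1}}2\log\frac{\kappa(r_{j+1})}{\kappa(r_j)}+C\log K .
\end{equation}
Write $S_j(q)=S_{r_j}(\mu_j,q)$. Let $\mathcal G_j$ be the event that $N_{r_i}(\mu_i,\square)\le e^{b_i}$ for all $\square$ and all $j_0\le i\le j$; thus $\mathcal G_{j_0-1}$ is the whole space. We claim that
\begin{equation}\label{induct}
\E[S_j(p_j);\mathcal G_{j-1}]\le\exp(p_jb_j-k_{j_0}).
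\end{equation}
For $j=j_0$ this follows from \eqref{start}. Below the barrier the tilt can be raised, because
$$S_j(p_{j+1})\le e^{(p_{j+1}-p_j)b_j}S_j(p_j)\quad\text{on }\mathcal G_j .$$
Next, $p_{j+1}^2\le C\kappa(r_j)$. If the constant in \eqref{bdef} is large, Lemma \ref{l-step}, applied conditionally on the noise up to time $T_j$, gives
$$\E[S_{j+1}(p_{j+1});\mathcal G_j]\le e^{p_{j+1}(b_{j+1}-b_j)}\,\E[S_j(p_{j+1});\mathcal G_j].$$
The last two displays prove \eqref{induct} by induction. Markov's inequality then gives $\PP(\mathcal G_{j-1}\setminus\mathcal G_j)\le e^{-k_{j_0}}$, so $\PP(\mathcal G_J^c)\le Je^{-K^{1/6}}$.

To evaluate $b_J$, let $y=k_{j+1}/k_j-1\le C/j$. Then
$$b_{j+1}-b_j=\sqrt{k_j}\,\big(y+\log(1+y)\big)+O(\log K)=4\big(\sqrt{k_{j+1}}-\sqrt{k_j}\big)+O(\log K).$$
Indeed, $y+\log(1+y)$ and $4(\sqrt{1+y}-1)$ differ by $O(y^3)$, and $\sqrt{k_j}\,y^3\le C$. Hence $b_J\le4\sqrt K+CK^{1/6}\log K$. A disc of radius $r$ meets at most nine squares of the $r$-grid, so \eqref{lost} completes the proof.\qed

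\medskip
For the lower bound we use a different family of scales. From here on,
$$J=\lfloor K^{1/4}\rfloor,\quad\ell=K/J,\quad r_j=e^{-j\ell},\quad\kappa_j=\kappa(r_j),\quad v_j=\log(\kappa_{j+1}/\kappa_j).$$
For $2\le j<J$ we have $v_j\asymp1/j$ and $\kappa_j\le\ell/v_j\le\kappa_{j+1}\le2\kappa_j$. Let $T=t-2\sum_{j=2}^{J-1}r_j^2$. Split $[T,t]$ into consecutive intervals $I_2',I_2,\dots,I_{J-1}',I_{J-1}$, with $|I_j'|=|I_j|=r_j^2$.

Apply $\U$ on the interval $I_j$ to Lebesgue measure, keeping only the paths that stay in $B(x,r_j)$. Let $W_j(x)$ be $r_{j+1}^{-2}$ times the resulting mass of $B(x,r_{j+1})$. The fields $W_j(\cdot)$ are stationary and independent. In addition, $W_j(x)$ and $W_j(y)$ are independent when $|x-y|>3r_j$.

\begin{lemma}\label{l-tail}
There are positive integers $d_j\le Cj^{3/4}\ell^{1/4}$ such that for every integer $p\in[4d_j,4\sqrt{\kappa_j}]$,
$$\PP\big(W_j(x)\ge e^{(p-2d_j)v_j}\big)\ge e^{-p^2v_j/2}.$$
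\end{lemma}

\noindent\textit{Proof of Lemma \ref{l-tail}:}
Take $x=0$, drop the index $j$, and put $\rho=r_j$, $\rho'=r_{j+1}$. We first show that for integers $2\le q\le4\sqrt\kappa$,
\begin{equation}\label{twosided}
\big|\log\E W^q-q^2v/2\big|\le\zeta:=C\sqrt\kappa .
\end{equation}
The upper bound is contained in \eqref{flat}.

For the lower bound, let $X^1,\dots,X^q$ be independent Brownian motions on $[0,\rho^2]$, with centered Gaussian starting points of covariance $(\rho')^2I$. Let $\mathcal C_i=\{|X_0^i|<\rho',\ \sup|X^i|<\rho\}$, so that $P(\mathcal C_i)\ge c$. By time reversal,
$$\E W^q\ge E\Big[\prod_i{\bf 1}_{\mathcal C_i}\prod_{i<l}\exp\int_0^{\rho^2}V(X_s^i-X_s^l)ds\Big].$$
As in \cite{CSZ23b}, we apply the Gaussian correlation inequality \cite{Ro14}. It states that under a centered Gaussian law, an intersection of symmetric convex sets has probability at least the product of their probabilities. The function $V$ is a positive mixture of indicators of centered discs. On expanding the exponentials, every factor above is thus a positive mixture of indicators of symmetric convex sets. Hence, with $R=X^1-X^2$,
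\begin{equation}\label{gci}
\E W^q\ge c^q\Big(E\exp\int_0^{\rho^2}V(R_s)ds\Big)^{\binom q2}.
\end{equation}
The process $R$ has generator $\Delta$. Let $b=\rho/\kappa\ge\eps$ and $\Phi(s,y)=f(y)(|y|^2+2(\rho^2-s))$. For $|y|\le b$,
$$(\partial_s+\Delta+V)\Phi=2f+4y\cdot\nabla f\ge0,$$
and $f(y)|y|^2$ increases with $|y|$. So $\Phi\le\kappa(b)(b^2+2\rho^2)$ both when $|y|=b$ and when $s=\rho^2$, $|y|\le b$. Optional stopping gives
$$E_y\exp\int_0^{\rho^2}V(R_s)ds\ge\frac{f(y)}{\kappa(b)}\cdot\frac{2\rho^2}{b^2+2\rho^2},$$
and this is trivially true for $|y|>b$ as well. We have $Ef(R_0)\ge\kappa(\rho')-C$ and $\kappa(b)=\kappa+\log\kappa$. The expectation on the right of \eqref{gci} is therefore at least $\exp(v-C\kappa^{-1}\log\kappa)$. This proves \eqref{twosided}.

Let $d=\lceil\sqrt{6\zeta/v}\,\rceil$ and $q=p-d$. Consider the law with density $W^q/\E W^q$. Use Markov's inequality for $W^{\pm d}$, together with \eqref{twosided} for $q$ and $q\pm d$. Under this law, each of the events $\{\pm(\log W-qv)>dv\}$ has probability at most $\exp(2\zeta-d^2v/2)\le1/4$. Thus
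$$\PP\big(W\ge e^{(q-d)v}\big)\ge\tfrac12e^{-q(q+d)v}\,\E W^q\ge e^{-(q+d)^2v/2},$$
as claimed.\qed

\medskip
Choose $p_j=\lfloor2\sqrt{\ell/v_j}\rfloor$, which is admissible because $j/\ell\to0$ uniformly. Let $a_j=(p_j-2d_j)v_j$ and
$$\mathcal A_x=\{W_j(x)\ge e^{a_j}\text{ for }2\le j<J\}.$$
Then $\pi_j:=\PP(W_j(x)\ge e^{a_j})\ge e^{-2\ell}$, and $\PP(\mathcal A_x)=\Pi:=\prod_j\pi_j$. By Cauchy--Schwarz, $\sqrt{\ell v_j}\ge\int_{\kappa_j}^{\kappa_{j+1}}k^{-1/2}dk$. Also $\sum_jd_jv_j\le CJ^{3/4}\ell^{1/4}$. Therefore
\begin{equation}\label{height}
\sum_ja_j\ge4\sqrt K-CK^{3/8}.
\end{equation}

Put $\rho=r_2$ and $\eta=\exp(-K^{1/4})$. Call a square $\square$ of the $\rho$-grid \emph{good} for a measure $\mu$ if
$$\mu(\square)\ge\eta^2\rho^2\quad\text{and}\quad N_\rho(\mu,\square)\le\eta^{-3}.$$
The square contains $n\asymp e^{2\ell(J-2)}$ points $x$ of $r\mathbb Z^2$. For each of them, apply $\U_{T,t}$ to $\mu|_\square$, keeping only the paths that stay in $B(x,3\rho)$. Let $Y(x)$ be $r^{-2}$ times the resulting mass of $B(x,r)$.

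\begin{lemma}\label{l-square}
Let $\mu$ be deterministic and $\square$ good for $\mu$, and set $\theta=\exp(\sum_ja_j-CK^{1/4})$. With probability at least $e^{-3\ell}$, the number of points $x$ with $Y(x)\ge\theta$ is at least $n\Pi e^{-\ell}$, and in particular is not zero.
\end{lemma}

\noindent\textit{Proof of Lemma \ref{l-square}:}
Average over the noise in the intervals $I_j'$, so that the paths have weight one there. Brownian motion killed on leaving $B(x,3r_j)$ has, at time $r_j^2$, transition density at least $cr_j^{-2}$ from $B(x,2r_j)$ to $B(x,r_j)$. Using this for $j=2,\dots,J-1$ in turn, we get
$$\E\big[Y(x)\,\big|\,\text{noise in }{\textstyle\bigcup_j}I_j\big]\ge c^J\rho^{-2}\mu(\square)\prod_jW_j(x).$$
On $\mathcal A_x$ the right side is at least $2\theta$, if the constant in $\theta$ is large. With $\mathcal B_x=\mathcal A_x\cap\{Y(x)\ge\theta\}$, it follows that $\E[Y(x);\mathcal B_x]\ge\theta\Pi\ge\Pi$.

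Let $q=\lfloor\sqrt K\rfloor$. Apply \eqref{rough} at the scale $\sqrt{t-T}\in[\rho,2\rho]$, where $\kappa\asymp K^{3/4}$. It gives $\|Y(x)\|_q\le\exp(C\sqrt K\log K)$. H\"older's inequality and $\Pi\ge e^{-2K}$ now yield
\begin{equation}\label{first}
\PP(\mathcal B_x)\ge\big(\Pi/\|Y(x)\|_q\big)^{q/(q-1)}\ge\Pi\exp(-C\sqrt K\log K).
\end{equation}

For two points $x,y$, let $i\ge2$ be the least index with $|x-y|>3r_i$, and let $i=J$ if there is none below $J$. By independence,
$$\PP(\mathcal B_x\cap\mathcal B_y)\le\PP(\mathcal A_x\cap\mathcal A_y)\le\Pi^2\prod_{2\le j<i}\pi_j^{-1}\le\Pi^2e^{2\ell(i-2)}.$$
Given $x$ and $i\ge3$, we have $|x-y|\le3r_{i-1}$, so there are at most $Cne^{-2\ell(i-3)}$ choices of $y$. Hence $\mathcal M=\sum_x{\bf 1}_{\mathcal B_x}$ satisfies $\E\mathcal M^2\le CJe^{2\ell}(n\Pi)^2$. Since $\sqrt K\log K=o(\ell)$, the lemma follows from \eqref{first} and the Paley--Zygmund inequality.\qed

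\medskip
As in \cite{FZ12}, we compensate for the small probability by the number of trials. Take concentric open discs $D_1\subset D_2\subset D_3$ with distinct radii and $\overline{D_3}\subset D$. Let $\mu=u(T,\cdot)$. The expected mass that moves from the complement of $D_2$ into $D_1$ during $[T,t]$ is at most $Ce^{-c/\rho^2}\le\eta$. By Markov's inequality,
$$\PP\big(u(t,D_1)>\sqrt\eta,\ \mu(D_2)<\eta\big)\le2\sqrt\eta .$$
By \eqref{start}, outside an event of probability $\eta$ we have $\rho^2\sum N_\rho(\mu,\square)^2\le CK/\eta$, where the sum is over the squares that meet $D_2$.

Suppose that this bound holds and that $\mu(D_2)\ge\eta$. The squares that meet $D_2$ and are not good then carry mass at most $CK\eta^2\le\eta/2$. A good square carries at most $\rho^2\eta^{-3}$. So $D_3$ contains at least $c\eta^4e^{4\ell}$ good squares at mutual distances greater than $7\rho$. Given $\mu$, the events of Lemma \ref{l-square} for these squares are independent. They all fail with probability at most $\exp(-c\eta^4e^\ell)\le\eta$. Since $u(t,B(x,r))\ge r^2Y(x)$, we conclude from \eqref{height} that
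\begin{equation}\label{lower}
\PP\Big(u(t,D_1)>\sqrt\eta,\ \sup_{x\in\overline{D_3}}u\big(t,\overline{B(x,r)}\big)<r^2e^{4\sqrt K-CK^{3/8}}\Big)\le4\sqrt\eta .
\end{equation}

Finally let $\eps\to0$. The event in \eqref{lower}, and the complement of the event in Lemma \ref{l-barrier}, correspond to vaguely open sets of measures. Both estimates therefore hold for $Z_t$. Their error probabilities are summable over integers $K$, and $Z_t(D_1)>0$ almost surely. The Borel--Cantelli lemma and the monotonicity of $Z_t(B(x,r))$ in $r$ give the theorem.\qed

\medskip
\noindent{\bf Remark}\quad
Lemma \ref{l-barrier} and \eqref{lower} hold for all $\eps\le r$. Taking $r=\eps$ shows that $\sup_{x\in D}\log(\eps^{-2}u(t,B(x,\eps)))$, divided by $\sqrt{|\log\eps|}$, converges in probability to $4$. This is a continuum version of the result of \cite{CNZ25} at $\hat\beta=1$.

\medskip
\noindent\textit{Proof of Theorem \ref{t-spec}:}
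We repeat both arguments, but stop raising the tilt at $p_*=\lfloor2\sqrt{\alpha K}\rfloor$. Write $\gamma=\gamma(\alpha)$.

In the proof of Lemma \ref{l-barrier}, take $p_{j+1}=2j^3\wedge p_*$. The exponents are still nondecreasing, so \eqref{induct} holds, and now $p_J=p_*$. Summing \eqref{bdef} gives
$$b_J=4\sqrt{\alpha K}+\frac{2(1-\alpha)K}{p_*}+\frac{p_*}2\log\frac1\alpha+o(\sqrt K).$$
With probability at least $1-e^{-K^{1/7}}$, both \eqref{lost} and $S_J(p_*)\le e^{p_*b_J}$ hold. In that case, any disc $B(x,r)$ with $x\in D$ and mass above $r^2e^{\gamma\sqrt K}$ meets a square of the $r$-grid of $\mu_J$-mass at least $r^2e^{\gamma\sqrt K}/10$. The set of such $x$ has area at most
$$Cr^2\,10^{p_*}\exp\big(p_*(b_J-\gamma\sqrt K)\big)=r^{2\alpha(1-\log\alpha)+o(1)}.$$

In the lower bound, take $p_j=\lfloor2\sqrt{\ell/v_j}\rfloor\wedge p_*$. Lemma \ref{l-tail} applies, since $d_j\le CK^{3/8}$, and we still have $\pi_j\ge e^{-2\ell}$. Now
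$$\sum_ja_j=\gamma\sqrt K+o(\sqrt K),\qquad-\log\Pi\le\sum_j\frac{p_j^2v_j}2=2\alpha K(1-\log\alpha)+o(K).$$
Lemma \ref{l-square} and the argument leading to \eqref{lower} are unchanged. On $\{u(t,D_1)>\sqrt\eta\}$, outside an event of probability $4\sqrt\eta$, they give at least $r^{-2+2\alpha(1-\log\alpha)+o(1)}$ points $x\in D_3\cap r\mathbb Z^2$ with
$$u(t,B(x,r))\ge r^2e^{(\gamma-o(1))\sqrt K}.$$
The same bound holds for $u(t,B(y,2r))$ whenever $y$ lies in one of the disjoint discs $B(x,r/2)$.

All error terms are uniform in $\eps\le r$. For a fixed level $h$, the area of $\{x\in D:\mu(B(x,r))>h\}$ is lower semicontinuous in $\mu$, by Fatou's lemma. The area of $\{x\in D:\mu(\overline{B(x,2r)})\ge h\}$ is upper semicontinuous. Both estimates therefore pass to $Z_t$. Apply the Borel--Cantelli lemma over integer $K$, for each rational $\alpha$. Monotonicity in $r$ and continuity of the exponents in $\alpha$ finish the proof.\qed

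\section{Discussion}

The main result of \cite{FZ12} is a slowdown of order $T^{1/3}$, and one may ask whether the heat flow shows it. By \cite{MZ16}, the slowdown for branching Brownian motion is proportional to $\int\sigma^{1/3}|\sigma'|^{2/3}$. For $\sigma(k)=k^{-1/2}$ the integrand is a multiple of $k^{-7/6}$, which is integrable at infinity. Heuristically, then, the slowdown contributes only a bounded term. The It\^o correction and the three-particle interaction should each contribute an amount of order $1/k$ per scale. This leads us to expect the following.

\begin{conjecture}
There is a deterministic $c_*\in\R$ such that $\log M_r-4\sqrt K-c_*\log K$ converges almost surely, as $r\to0$, to a finite random limit.
\end{conjecture}

The exponents $3/8$ and $1/6$ in Theorem \ref{t-max} come from our choice of scales. A proof of the conjecture along our lines would require the term of order $q^3$ in Lemma \ref{l-mom} to be evaluated, whereas we only bound it.

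All our statements concern a fixed time $t$. We have not studied the supremum over space and time together, or the set of times at which the constant $4$ is exceeded.

\end{document}
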